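\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\dist}{dist}

\title{A short proof of rigidity for proper colorings of $\Z^{\MakeLowercase{d}}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Peled and Spinka proved that uniformly random proper $q$-colorings of $\Z^d$ have long-range order when $d\ge Cq^{10}\log^2 q$. We give a short, self-contained proof of their theorem. It is a Peierls argument in which a contour is recorded only along a sparse family of parallel lines. It uses no entropy inequalities and no approximation theory for odd cutsets. The proof works whenever $d\ge Cq\log q$, which is optimal up to the logarithm, and it bounds the probability that a vertex violates the boundary pattern by $e^{-d/(200q)}$, which is optimal up to the constant.
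\end{abstract}

\maketitle

\section{Introduction and results}

Can the boundary of a large domain in $\Z^d$ dictate which colors a random proper coloring uses deep inside it? There is a natural way for this to happen. Split the set of colors $[q]=\{1,\dots,q\}$ into two parts $A$ and $B$, and use only $A$ on the even sublattice and only $B$ on the odd one. Every such assignment is proper, and the most productive splittings are those into parts as equal as possible. Peled and Spinka~\cite{PS} showed that in high dimensions, once such a splitting is imposed on the boundary, a typical coloring obeys it at nearly every vertex. The purpose of this paper is to prove their theorem by a much simpler argument.

We use their terminology. A \emph{dominant pattern} is an ordered partition $(A,B)$ of $[q]$ into parts of sizes $\lfloor q/2\rfloor$ and $\lceil q/2\rceil$, in either order. A vertex is \emph{in the $(A,B)$-pattern} if it is even with a color from $A$, or odd with a color from $B$. A \emph{domain} is a finite, non-empty, connected set $\Lambda\subset\Z^d$ with connected complement. We write $\Pr_{\Lambda,(A,B)}$ for the uniform measure on those proper $q$-colorings of $\Lambda$ in which every vertex having a neighbor outside $\Lambda$ is in the $(A,B)$-pattern.

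\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. If $q\ge3$ and
\begin{equation}\label{eq:dim}
d\ge Cq\log q,
\end{equation}
then for every dominant pattern $(A,B)$, every domain $\Lambda\subset\Z^d$ and every $v\in\Lambda$,
\begin{equation}\label{eq:main}
\Pr_{\Lambda,(A,B)}\big(v\text{ is not in the $(A,B)$-pattern}\big)\le e^{-\frac{d}{200q}}.
\end{equation}
\end{thm}

The main theorem of Peled and Spinka~\cite[Theorem~1.1]{PS} assumes that $d\ge Cq^{10}\log^2q$ and bounds the same probability by $\exp(-d/(q^3(q+\log d)))$. Theorem~\ref{thm:main} contains it: their assumption implies~\eqref{eq:dim}, and $q^2(q+\log d)\ge200$ once $d\ge e^{20}$.

There is little room for further improvement. The model has a unique Gibbs state when $q>4d$ (see~\cite{SS}), so at most the logarithm can be removed from~\eqref{eq:dim}. The exponent in~\eqref{eq:main} has the right order: if $|B|\ge|A|$ and $\Lambda$ consists of an even vertex $v$ and its neighbors, then the probability in question is at least $\frac12(1-1/|B|)^{2d}\ge\frac12\,4^{-4d/q}$.

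By~\eqref{eq:main} and the symmetry between colors, subsequential infinite-volume limits of the measures $\Pr_{\Lambda,(A,B)}$ are distinct Gibbs states for distinct dominant patterns. The paper~\cite{PS} goes on to prove convergence of these measures and to classify the Gibbs states of maximal entropy, and it also treats products of a lattice with a torus. We do not revisit those further results.

\subsection{Discussion and background}

Ordering of this kind was predicted for three colors by Koteck\'y~\cite{Kot}, and was proved in high dimensions by Peled~\cite{Pel} and by Galvin, Kahn, Randall and Sorkin~\cite{GKRS}. For general $q$, the only earlier proof known to us is that of~\cite{PS}, which is surveyed in~\cite{PSlec} and extended to other spin systems in~\cite{PSspin}. It combines two substantial tools. The first is the approximation of odd cutsets, going back to Sapozhenko~\cite{Sap} and Galvin--Kahn~\cite{GK}, carried out there for all dominant patterns at once. The second is the method of Kahn~\cite{Kahn} and Engbers--Galvin~\cite{EG} based on Shearer's inequality, refined so as to exploit several kinds of partial information on a contour. Neither tool is needed below.

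We do keep two ideas from~\cite{PS}. One is to classify a vertex by the set of colors on its neighbors, a statistic which is also central to the entropy method. The other is the repair transformation, which permutes the colors in the regions enclosed by a contour and, when necessary, shifts them by one step as in Dobrushin's work~\cite{Dob}.

The work closest to ours in method is that of Hadas and Peled~\cite{HP}, who proved long-range order for the hard-core model on $\Z^d$ at fugacities above $C(\log d)/d$. They record on one sublattice whether a vertex has an occupied neighbor, extend this field to the other sublattice by majority, and measure its roughness by counting the edges across which it changes. They then weigh the gain from exposing sparse information against the cost of encoding that information, both in terms of the roughness. Our labels and energy are a color-by-color version of this field and its roughness, and Section~\ref{sec:choose} follows the same principle of sparse exposure. Their argument is an entropy computation on a finite graph, transferred to $\Z^d$ by reflection positivity, a technique tied to periodic boundary conditions. What we add is an elementary counting version of sparse exposure for colorings, and a way to confine it to a single contour (the \emph{anchors} below). The latter is what allows for arbitrary domains.

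Two minor ingredients are also borrowed. The sets in Lemma~\ref{lem:lines} are a variant of the linear perfect codes of Golomb and Welch~\cite{GW}, and the use of unit squares in Section~\ref{sec:construct} is in the spirit of Tim\'ar~\cite{Tim}. No result from the literature is used in the proof of Theorem~\ref{thm:main}.

\subsection{Organization}

Section~\ref{sec:overview} describes the argument informally, and Section~\ref{sec:prelim} contains notation and two elementary lemmas. In Section~\ref{sec:steps} we define contours and their sketches, state the estimates that we need, and deduce Theorem~\ref{thm:main}. The estimates are proved in Sections~\ref{sec:contours}--\ref{sec:sketches}.

\section{Overview of proof}\label{sec:overview}

Nothing in this section is used later.

\subsection{Counting with lists}

The \emph{palette} $\phi(v)$ of an odd vertex $v$ is the set of colors on its neighbors. Suppose that we are told the palettes on a set $R$ which contains a neighbor of every vertex. We may then specify a coloring in two rounds. First, each even vertex takes a color from the palette of a neighbor in $R$. After that all palettes are known, and each odd vertex $v$ has $q-|\phi(v)|$ options. If $R$ is random and the neighbor used by each even vertex is uniformly distributed, then the geometric mean of the total number of options is
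\[
\prod_{v\text{ odd}}|\phi(v)|\,(q-|\phi(v)|).
\]
Each factor is at most $|A||B|$, its value for colorings which obey the pattern everywhere.

Now give each even vertex \emph{two} independent neighbors in $R$, and let it choose from the intersection of their palettes. This saves options wherever the palettes vary. The total saving is a factor $e^{-c\cE/(qd)}$, where the energy $\cE$ counts changes of palette across edges, together with palettes of the wrong size.

\subsection{Paying for the information}

We take $R$ to be a union of parallel lines, of density at most $2/d$, and record only the places where the palette changes along these lines. This involves one direction out of $d$, and at most a fraction $2/d$ of the lines in that direction. Hence there are only $O(\cE/d^2)$ changes on average. Each costs a factor $d^{O(1)}$ to record, so the saving wins when $d$ is a large multiple of $q\log d$.

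\subsection{Localization and repair}

The count should be applied only to a disordered region $S$ surrounding a given vertex. We take $S$ to be a neighborhood of a well-separated set of defects, called anchors. Each anchor accounts for energy of order $d^2$, so describing $S$ adds only $O(\cE/d^2)$ items to the record. Finally, the components of the complement of $S$ are brought to the boundary pattern by permuting colors and shifting, which lets us compare the count with the total number of colorings.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Distances are graph distances in $\Z^d$, and $e_1,\dots,e_d$ is the standard basis. We write $x\sim y$ for adjacency, $N(x)$ for the set of neighbors of $x$, and $U^{+r}$ for the set of vertices within distance $r$ of $U$, with $x^{+r}:=\{x\}^{+r}$. Note that $|x^{+r}|\le(2d+1)^r$. For a finite set $S$, the complement $S^c$ has exactly one infinite component. The complement of that component is the \emph{hull} of $S$, denoted $\bar S$.

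A set $P\subset[q]$ is \emph{balanced} if $|P|\in\{\lfloor q/2\rfloor,\lceil q/2\rceil\}$. A colored vertex \emph{follows} $P$ if it is even and its color is in $P$, or it is odd and its color is not in $P$. Two adjacent vertices which follow the same set have different colors. Symmetric difference is denoted by $\sd$. We assume throughout that $d\ge q\ge3$, as we may by~\eqref{eq:dim}.

\subsection{Gradients}

\begin{lemma}\label{lem:gradient}
Let $\omega$ assign a subset of $[q]$ to each edge of $\Z^d$. If the symmetric difference of the four values of $\omega$ around every unit square is empty, then there is $\tau\colon\Z^d\to2^{[q]}$ with $\omega(xy)=\tau(x)\sd\tau(y)$ for all $x\sim y$. Its value at one vertex may be prescribed.
\end{lemma}

\begin{proof}
Let $\tau(x)$ be the symmetric difference of the prescribed value and the values of $\omega$ along a walk from the given vertex to $x$. Any two such walks are related by exchanging consecutive perpendicular steps and by inserting or deleting backtracks. These operations do not change the result.
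\end{proof}

\subsection{Sparse families of lines}

For $i,a\in[d]$, define
\[
R_{i,a}:=\Big\{x\in\Z^d:\ \sum_{j=1}^d(j-i)x_j\equiv a\pmod d\Big\}.
\]

\begin{lemma}\label{lem:lines}
For each $i$, the sets $R_{i,1},\dots,R_{i,d}$ partition $\Z^d$. Each of them is a union of lines parallel to $e_i$ and contains exactly two neighbors of every vertex.
\end{lemma}

\begin{proof}
The coefficient of $x_i$ vanishes. As $j$ runs over $[d]$, the coefficient $j-i$ takes each value modulo $d$ once. Thus $R_{i,a}$ contains exactly one of the vertices $x+e_j$ and exactly one of the vertices $x-e_j$.
\end{proof}

\section{Main steps of proof}\label{sec:steps}

\subsection{Notation}

Fix a dominant pattern $(A,B)$, a domain $\Lambda$ and a vertex $v_0\in\Lambda$. Let
\[
\Lambda^\circ:=\{x:x^{+1}\subset\Lambda\}\qquad\text{and}\qquad Q:=\Lambda^{+20}.
\]
Let $\Omega$ be the set of proper $q$-colorings of $Q$ in which all vertices of $Q\setminus\Lambda^\circ$ follow $A$. No vertex outside $\Lambda$ is adjacent to $\Lambda^\circ$, so all colorings in the support of $\Pr_{\Lambda,(A,B)}$ have the same number of extensions to $\Omega$. Call $f\in\Omega$ \emph{bad} if $v_0$ does not follow $A$. Our task is to bound the proportion of bad colorings in $\Omega$.

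\subsection{Palettes, anchors and labels}

Let $f\in\Omega$. For even $u$, put $F(u):=\{f(u)\}$ if $u\in\Lambda$, and $F(u):=A$ otherwise. The \emph{palette} of an odd vertex $v\in\Z^d$ is
\[
\phi(v):=\bigcup_{u\sim v}F(u).
\]
Palettes depend only on the colors of even vertices. Since $f$ is proper and $Q\setminus\Lambda^\circ$ follows $A$,
\begin{equation}\label{eq:palette}
f(u)\in\phi(v)\ \text{ for even $u\in Q$ and $v\sim u$},\qquad f(v)\notin\phi(v)\ \text{ for odd $v\in Q$}.
\end{equation}
As $\Lambda^c$ is infinite and connected, each of its vertices has a neighbor in $\Lambda^c$. Also, it has no neighbor in $\Lambda^\circ$. Hence
\begin{equation}\label{eq:outside}
\phi(v)=A\qquad\text{for odd }v\notin\Lambda.
\end{equation}

An odd vertex $t$ is a \emph{defect} if at least one of the following holds:
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} $\phi(w)\not\subset\phi(t)$ for some $w$ at distance two from $t$;
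\item\label{D2} $\phi(w)$ is unbalanced for every $w$ at distance two from $t$.
\end{enumerate}
By~\eqref{eq:outside}, all defects lie in $\Lambda^{+2}$. Choose a maximal set $\cT$ of defects whose pairwise distances exceed $10$, and call its elements \emph{anchors}. Every defect is within distance $10$ of an anchor. For each anchor $t$, choose a color $c_t\notin\phi(t)$. If \ref{D1} holds, we require that $c_t\in\phi(w)$ for some $w$ at distance two from $t$. Otherwise we take $c_t:=f(t)$.

We now give every vertex a \emph{label} $\sigma(x)\subset[q]$. For odd $v$, let $\sigma(v):=\phi(v)$. For even $u$, let
\begin{equation}\label{eq:label}
\sigma(u):=\big\{c:\ c\in\phi(v)\text{ for at least $d$ neighbors $v$ of $u$}\big\}\setminus\{c_t:\ t\in\cT\cap N(u)\}.
\end{equation}

\subsection{Contours}

The first proposition isolates one cluster of anchors surrounding $v_0$, and erases the changes of label caused by all other clusters.

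\begin{prop}\label{prop:contour}
For every bad $f$ there are a non-empty set $T\subset\cT$ and a function $\psi\colon\Z^d\to2^{[q]}$ such that, with $S:=T^{+15}$:
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item\label{C1} $S$ is a connected component of $\cT^{+15}$, $T=\cT\cap S$, and $v_0\in\bar S$.
\item\label{C2} $\psi=\sigma$ on $S^{+1}$.
\item\label{C3} If $x\notin S$, then $\psi(x)$ is balanced and $\psi$ is constant on $x^{+3}$.
\item\label{C4} If $x\notin S$ and $\psi(x)\ne A$, then $x^{+2}\subset\Lambda$.
\item\label{C5} Every $x\in S^{+1}\setminus S$ follows $\psi(x)$.
\end{enumerate}
\end{prop}

For each bad $f$ we fix such a pair $(T,\psi)$, the \emph{contour} of $f$. Note that $S^{+1}\subset Q$, and that $\psi=A$ outside $Q$ by~\ref{C4}. The \emph{energy} of the contour is $\cE:=D+K$, where
\[
D:=\sum_{\text{edges }xy}|\psi(x)\sd\psi(y)|,\qquad K:=\big|\{v\text{ odd}:\psi(v)\text{ is unbalanced}\}\big|.
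\]

\begin{lemma}\label{lem:energy}
The contour of every bad coloring satisfies $\cE\ge\frac1{20}d^2|T|$.
\end{lemma}

\subsection{Sketches}

Let $f$ be bad and let $i,a,b\in[d]$. Put $R:=R_{i,a}\cup R_{i,b}$, and record the changes of $\psi$ along the lines of $R$ in the set
\[
J:=\big\{(x,c):\ x\in R,\ c\in\psi(x)\sd\psi(x+e_i)\big\}.
\]
By~\ref{C3}, $J\subset S\times[q]$. The corresponding \emph{sketch} of $f$ and its \emph{size} are
\[
\gamma:=\big(T,(c_t)_{t\in T},i,a,b,J\big)\qquad\text{and}\qquad|\gamma|:=|T|+|J|\ge1.
\]
To each even vertex $u$ we assign the \emph{list}
\[
L(u):=\Big(\bigcap_{v\in N(u)\cap R}\psi(v)\Big)\setminus\{c_t:\ t\in T\cap N(u)\}.
\]
By~\eqref{eq:palette}, \ref{C2} and~\ref{C3},
\begin{equation}\label{eq:list}
f(u)\in L(u)\ \text{ for even }u\in S,\qquad L(u)=\psi(u)\ \text{ for even }u\notin S.
\end{equation}

Observe that
\begin{equation}\label{eq:determines}
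\text{the sketch determines $S$, all the lists, and the restriction of $\psi$ to $S^c$.}
\end{equation}
Indeed, $\psi$ equals $A$ far along each line of $R$, so $J$ determines $\psi$ on $R$, and hence the lists. Every $x\notin S$ has a neighbor in $R$, whose value under $\psi$ is $\psi(x)$ by~\ref{C3}.

Finally, we compare the number of options at each vertex with the number it has in the boundary pattern. Define
\[
m(x):=\begin{cases}|L(x)|&x\text{ even},\\ q-|\psi(x)|&x\text{ odd},\end{cases}\qquad
m_0(x):=\begin{cases}|A|&x\text{ even},\\ |B|&x\text{ odd},\end{cases}\qquad
W:=\prod_{x\in\Z^d}\frac{m(x)}{m_0(x)}.
\]
All factors are positive, by~\eqref{eq:palette}, \eqref{eq:list}, \ref{C2} and~\ref{C3}. Those with $x\notin Q$ equal $1$.

\begin{prop}\label{prop:gain}
For every bad $f$ there are $i,a,b\in[d]$ for which $W\le\exp\big(-\frac{d}{100q}|\gamma|\big)$.
\end{prop}

Fix such a triple for each bad $f$, and denote the resulting sketch and weight by $\gamma(f)$ and $W(f)$. Let $\Omega_\gamma$ be the set of bad colorings with $\gamma(f)=\gamma$.

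\subsection{Unlikeliness of sketches}

Two more estimates complete the argument.

\begin{prop}\label{prop:repair}
For every sketch $\gamma$, we have $\sum_{f\in\Omega_\gamma}W(f)^{-1}\le|\Omega|$.
\end{prop}

\begin{lemma}\label{lem:count}
There is an absolute constant $C_0$ such that, for every $n\ge1$, at most $d^{C_0n}$ sketches of size $n$ arise from bad colorings.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:gain} and~\ref{prop:repair} give $|\Omega_\gamma|\le e^{-d|\gamma|/(100q)}|\Omega|$. By Lemma~\ref{lem:count}, the proportion of bad colorings is therefore at most
\[
\sum_{n\ge1}r^n,\qquad\text{where }r:=d^{C_0}e^{-\frac d{100q}}.
\]
Since $d/\log d$ is increasing, \eqref{eq:dim} with a large enough $C$ implies that $\frac d{200q}\ge C_0\log d+\log2$. Then $r\le\frac12e^{-d/(200q)}$, and the sum is at most $2r\le e^{-d/(200q)}$.
\end{proof}

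\section{Contours}\label{sec:contours}

\subsection{Constructing the contour}\label{sec:construct}

We first check that labels behave well away from the anchors.

\begin{lemma}\label{lem:quiet}
Let $f\in\Omega$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $x\sim y$ and $\sigma(x)\ne\sigma(y)$, then some anchor is within distance $12$ of both $x$ and $y$.
\item If $x\in Q\setminus\cT^{+15}$, then $\sigma(x)$ is balanced and $x$ follows $\sigma(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that an even vertex $u$ is adjacent to no defect. As \ref{D1} fails at each neighbor, all neighbors of $u$ have the same palette, and by~\eqref{eq:label} this palette is $\sigma(u)$. Thus the even endpoint of $xy$ is adjacent to a defect, and that defect is within distance $10$ of an anchor.

(b) Take an odd $v\in x^{+1}$. By (a), $\sigma(x)=\phi(v)$, so $x$ follows $\sigma(x)$ by~\eqref{eq:palette}. There is no defect in $v^{+2}$. Since \ref{D2} fails at $v$, some $w$ at distance two from $v$ has a balanced palette. Since \ref{D1} fails at both $v$ and $w$, we have $\phi(v)=\phi(w)$.
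\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contour}]
Let $S_1,\dots,S_k$ be the connected components of $\cT^{+15}$ and put $T_j:=\cT\cap S_j$, so that $S_j=T_j^{+15}$. Define $\omega_j(xy):=\sigma(x)\sd\sigma(y)$ on the edges inside $S_j$, and $\omega_j:=\emptyset$ on all other edges. By Lemma~\ref{lem:quiet}(a), $\omega_j$ is empty except on edges inside $T_j^{+12}$. A unit square containing such an edge lies inside $S_j$, so $\omega_j$ satisfies the assumption of Lemma~\ref{lem:gradient}. We obtain a function $\tau_j$ with gradient $\omega_j$. It is constant on each component of $S_j^c$, and we normalize it to be empty outside $\bar S_j$. Then
\begin{equation}\label{eq:decomp}
\sigma=A\sd\tau_1\sd\cdots\sd\tau_k,
\end{equation}
because the two sides change in the same way across every edge and agree at distant odd vertices.

If $v_0$ belonged to none of the hulls $\bar S_j$, then $\sigma(v_0)=A$ by~\eqref{eq:decomp}, and $v_0$ would follow $A$ by Lemma~\ref{lem:quiet}(b). As $f$ is bad, we may therefore choose $j$ with $v_0\in\bar S_j$ and, subject to this, with $|\bar S_j|$ maximal. Set
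\[
T:=T_j,\qquad S:=S_j,\qquad\psi:=A\sd\tau_j.
\]
Property~\ref{C1} is immediate.

For~\ref{C2}, let $l\ne j$. The set $S^{+1}$ is connected and disjoint from $S_l$, so it lies in a single component of $S_l^c$. If this component were finite, then $S_l\cup(\bar S_l)^c$ would be an infinite connected set avoiding $S$. This would give $\bar S\subset\bar S_l\setminus S_l$, contrary to the choice of $j$. Hence $\tau_l$ is empty on $S^{+1}$, and~\ref{C2} follows from~\eqref{eq:decomp}.

Vertices of $S^{+1}\setminus S$ lie in $Q\setminus\cT^{+15}$. By~\ref{C2} and Lemma~\ref{lem:quiet}(b), each such vertex $x$ follows $\psi(x)$, and $\psi(x)$ is balanced. This proves~\ref{C5}. It also proves the first part of~\ref{C3}, since each component of $S^c$ contains such a vertex and $\psi$ is constant on it. The second part of~\ref{C3} holds because $x^{+3}$ avoids $T^{+12}$ when $x\notin S$.

For~\ref{C4}, consider two odd vertices $v,w\notin\Lambda$ at distance two. If both are in $S$, then $\psi(v)=\psi(w)$ by~\ref{C2} and~\eqref{eq:outside}. Otherwise the same equality holds by~\ref{C3}. Since $\Lambda^c$ is connected and $\psi=A$ outside $\bar S$, it follows that $\psi=A$ at every odd vertex of $\Lambda^c$. If $x\notin S$ and $x^{+2}\not\subset\Lambda$, then $x^{+3}$ contains such a vertex, and so $\psi(x)=A$ by~\ref{C3}.
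\end{proof}

\subsection{The energy near an anchor}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
The balls $t^{+5}$, $t\in T$, are disjoint, and $\psi=\sigma$ on them. It suffices to show that the vertices and edges inside each ball contribute at least $d^2/20$ to $\cE$. If $t$ satisfies~\ref{D2}, then the $2d^2$ vertices at distance two from $t$ are counted by $K$.

Otherwise $t$ satisfies~\ref{D1}, and there is a walk $t,z,w,x$ with $c_t\in F(x)$. The color $c_t$ belongs to the label of every neighbor of $x$. By~\eqref{eq:label}, it belongs to the label of no neighbor of $t$. Consequently, for each $1\le j<k\le d$, the label changes across some edge of the walk
\[
t+e_j,\quad t+e_j+e_k,\quad z+e_j+e_k,\quad w+e_j+e_k,\quad x+e_j+e_k,\quad x+e_j.
\]
These walks stay in $t^{+5}$. An edge, together with its position in the walk, determines $(j,k)$, so no edge is used by more than five of them. The contribution to $D$ is thus at least $\frac15\binom d2\ge d^2/20$.
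\end{proof}

\section{Repair transformation}\label{sec:repair}

In this section we prove Proposition~\ref{prop:repair}. Fix a sketch $\gamma$ with $\Omega_\gamma\ne\emptyset$. By~\eqref{eq:determines}, the set $S$, the lists, and the values of $\psi$ outside $S$ are common to all $f\in\Omega_\gamma$. Let
\[
\cF:=\{f|_{Q\setminus S}:f\in\Omega_\gamma\}.
\]
We write $m_f$ for the function $m$ associated with $f$.

\subsection*{Step 1: counting inside $S$}
Given $\xi\in\cF$, extend it to $Q$ at random as follows. First color each even $u\in S$ uniformly from $L(u)$. This determines all palettes. Then color each odd $v\in S$ uniformly from $[q]\setminus\phi(v)$, giving up if this set is empty. All choices are made independently. By~\eqref{eq:palette}, \eqref{eq:list} and~\ref{C2}, any $f\in\Omega_\gamma$ extending $\xi$ is produced with probability $\prod_{x\in S}m_f(x)^{-1}$. These probabilities sum to at most $1$ for each $\xi$, so
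\begin{equation}\label{eq:kraft}
\sum_{f\in\Omega_\gamma}\ \prod_{x\in S}m_f(x)^{-1}\le|\cF|.
\end{equation}

\subsection*{Step 2: repairing outside $S$}
For each balanced set $P$, fix a permutation $\pi_P$ of $[q]$ and a vector $s_P$ as follows. If $|P|=|A|$, take $\pi_P(P)=A$ and $s_P=0$, with $\pi_A$ the identity. Otherwise $|P|=|B|$, and we take $\pi_P(P)=B$ and $s_P=e_1$. In both cases, if a vertex $x$ with color $c$ follows $P$, then $x+s_P$ with color $\pi_P(c)$ follows $A$.

For $x\in Q\setminus S$, let $\theta(x):=x+s_{\psi(x)}$. By~\ref{C4}, $\theta(x)\in\Lambda^\circ$ whenever $\psi(x)\ne A$, so $\theta$ maps into $Q$. If $\dist(\theta(x),\theta(y))\le1$, then $\dist(x,y)\le2$, and~\ref{C3} gives
\begin{equation}\label{eq:rigid}
\psi(x)=\psi(y)\qquad\text{and}\qquad\theta(x)-\theta(y)=x-y.
\end{equation}
In particular, $\theta$ is injective. Let $S':=Q\setminus\theta(Q\setminus S)$.

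Given $\xi\in\cF$, define a coloring $g$ of $Q$ by setting $g(\theta(x)):=\pi_{\psi(x)}(\xi(x))$ for $x\in Q\setminus S$, and coloring $S'$ in any way such that all its vertices follow $A$. We claim that $g\in\Omega$.

A vertex of $Q\setminus\Lambda^\circ$ either lies in $S'$, or has the form $\theta(x)=x$ with $\psi(x)=A$ and keeps its color. In both cases it follows $A$. Edges inside $S'$ are properly colored, and so are edges inside $\theta(Q\setminus S)$, by~\eqref{eq:rigid}. It remains to consider an edge between $\theta(x)$ and some $y\in S'$. The vertex $x':=y-s_{\psi(x)}$ is a neighbor of $x$. It lies in $Q$, since either $x'=y$ or $x^{+2}\subset\Lambda$, and it satisfies $\psi(x')=\psi(x)$ by~\ref{C3}. If $x'\notin S$, we would have $y=\theta(x')$, which is impossible. Hence $x'\in S$, and $x$ follows $\psi(x)$ in $\xi$ by~\ref{C5}. Thus both $\theta(x)$ and $y$ follow $A$ in $g$, and the claim is proved.

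There are $M:=\prod_{y\in S'}m_0(y)$ ways to color $S'$, and $\xi$ can be read off from $g$. Therefore
\begin{equation}\label{eq:inject}
M|\cF|\le|\Omega|.
\end{equation}

\subsection*{Step 3: comparing the counts}
Let $f\in\Omega_\gamma$ and $x\in Q\setminus S$. By~\eqref{eq:list}, $m_f(x)$ equals $|\psi(x)|$ if $x$ is even and $q-|\psi(x)|$ if $x$ is odd. Since $\theta$ changes the parity of $x$ exactly when $|\psi(x)|\ne|A|$, this says that $m_f(x)=m_0(\theta(x))$. Cancelling these factors,
\[
W(f)=\frac{\prod_{x\in Q}m_f(x)}{\prod_{y\in Q}m_0(y)}=\frac1M\prod_{x\in S}m_f(x).
\]
Together with~\eqref{eq:kraft} and~\eqref{eq:inject}, this gives $\sum_{f\in\Omega_\gamma}W(f)^{-1}\le M|\cF|\le|\Omega|$. \qed

\section{Sketches}\label{sec:sketches}

\subsection{Choosing a sketch}\label{sec:choose}

\begin{proof}[Proof of Proposition~\ref{prop:gain}]
Fix a bad coloring and its contour, and let $i,a,b$ be independent and uniform in $[d]$. We first show that every even vertex $u$ satisfies
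\begin{equation}\label{eq:local}
\E\log|L(u)|\le\frac1{2d}\sum_{y\sim u}\Big(\log|\psi(y)|-\frac{|\psi(u)\sd\psi(y)|}{2q}\Big).
\end{equation}
For $u\notin S$ this is an equality, by~\eqref{eq:list} and~\ref{C3}.

Let $u\in S$. Using two independent fair coins, let $v$ be one of the two neighbors of $u$ in $R_{i,a}$, and let $w$ be one of the two in $R_{i,b}$. By Lemma~\ref{lem:lines}, $v$ and $w$ are independent and uniform in $N(u)$. Since $L(u)\subset\psi(v)\cap\psi(w)$ and $|\psi(v)|\le q$,
\begin{equation}\label{eq:log}
\log|L(u)|\le\log|\psi(v)|-\tfrac1q\,|\psi(v)\setminus L(u)|.
\end{equation}
Fix a color $c$. Let $p$ be the fraction of neighbors $y$ of $u$ with $c\in\psi(y)$, and let $\delta$ be the fraction with $c\in\psi(u)\sd\psi(y)$. Recall that $\psi=\sigma$ on $u^{+1}$, and that any anchor adjacent to $u$ belongs to $T$ by~\ref{C1}. If $c=c_t$ for such an anchor, then $c$ is in neither $\psi(u)$ nor $L(u)$, so
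\[
\Pr\big(c\in\psi(v)\setminus L(u)\big)=p=\delta.
\]
Otherwise $\delta=\min\{p,1-p\}$ by~\eqref{eq:label}, and
\[
\Pr\big(c\in\psi(v)\setminus L(u)\big)\ge\Pr\big(c\in\psi(v)\setminus\psi(w)\big)=p(1-p)\ge\delta/2.
\]
Summing over $c$ and taking expectations in~\eqref{eq:log} proves~\eqref{eq:local}.

Now subtract $\log|A|$ from both sides of~\eqref{eq:local}, sum over all even $u$, and add the terms of $\log W$ which come from odd vertices. Only finitely many terms are non-zero, and each odd vertex has $2d$ neighbors, so
\[
\E\log W\le\sum_{y\text{ odd}}\log\frac{|\psi(y)|\,(q-|\psi(y)|)}{|A||B|}-\frac D{4qd}.
\]
A term of the last sum vanishes if $\psi(y)$ is balanced. Otherwise it is at most
\[
\log\Big(1-\frac1{|A||B|}\Big)\le-\frac4{q^2}\le-\frac1{4qd}.
\]
Hence
\begin{equation}\label{eq:gain}
\E\log W\le-\frac{\cE}{4qd}.
\end{equation}

On the other hand, given $i$, each vertex lies in $R$ with probability at most $2/d$. Thus
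\[
\E|J|\le\frac1d\sum_{j=1}^d\frac2d\sum_{x\in\Z^d}|\psi(x)\sd\psi(x+e_j)|=\frac{2D}{d^2},
\]
and Lemma~\ref{lem:energy} yields $\E|\gamma|\le22\,\cE/d^2$. Combining this with~\eqref{eq:gain},
\[
\E\Big[\log W+\frac d{100q}|\gamma|\Big]\le\Big(-\frac14+\frac{22}{100}\Big)\frac{\cE}{qd}\le0.
\]
Some triple $(i,a,b)$ therefore makes the expression in brackets non-positive.
\end{proof}

\subsection{Counting sketches}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
We count the sketches with $|T|=k$ and $|J|=j$, where $k\ge1$ and $k+j=n$. Write $\Delta:=2d+1$.

Since $S=T^{+15}$ is connected, $T$ has a spanning tree in which adjacent points are at distance at most $31$. In particular, $S$ has diameter at most $31k$. As $v_0\in\bar S$, both rays from $v_0$ in the directions $\pm e_1$ meet $S$, so $v_0+\ell e_1\in S$ for some $0\le\ell\le31k$. Hence $T$ contains a point of a fixed set of size at most $(31k+1)\Delta^{15}$. From this point, a traversal of the tree visits all of $T$ in $2(k-1)$ steps, each of length at most $31$. The number of possibilities for $T$ is thus at most $(31k+1)\Delta^{15}\Delta^{62(k-1)}$.

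There are at most $q^k$ choices for the colors $(c_t)_{t\in T}$, and $d^3$ choices for $(i,a,b)$. Finally, $J$ is a subset of $S\times[q]$, which has at most $kq\Delta^{15}$ elements. The number of choices for $J$ is therefore at most
\[
\frac{(kq\Delta^{15})^j}{j!}\le e^k(q\Delta^{15})^j.
\]
Multiplying these bounds, summing over $1\le k\le n$ and using $3\le q\le d$, we obtain at most $d^{C_0n}$ sketches for a suitable absolute constant $C_0$.
\end{proof}

\end{document}
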